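# An h-principle for Rarita–Schwinger fields, and harmonic spinors in dimensions four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed spin manifold of dimension 4, 7 or 8 carries a smooth metric with a nowhere vanishing Rarita–Schwinger field. In fact, the metric and the field can both be prescribed up to an arbitrarily small uniform error. We also prove that every closed spin manifold of dimension 4 or 5 carries a metric with a nonzero harmonic spinor, which settles the remaining cases of the Bär–Dahl conjecture. The first result rests on a general h-principle for smooth solutions of underdetermined quasilinear systems.

## 1. Introduction

Manifolds are closed and connected, and spin structures are fixed. Clifford multiplication is written $\gamma_x$ or $\gamma(x)$, with $\gamma_x^2=-|x|^2$ and $\gamma_a=\gamma(e_a)$.

A *Rarita–Schwinger (RS) field* is a spinor-valued one-form $\Psi=\sum e_a\otimes\Psi_a$ satisfying
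$$\sum_a\gamma_a\Psi_a=0,\qquad \sum_a\gamma_a\nabla_{e_a}\Psi=0 .$$
For a given metric this system is overdetermined: it forces $\sum \mathrm{Ric}_{ab}\gamma_a\Psi_b=0$. The basic question is what the existence of a solution says about the manifold.

To my knowledge, all previous compact examples come from special geometry. Homma and Semmelmann [HS] found RS fields on Einstein manifolds, including symmetric spaces and manifolds of special holonomy. Bär and Mazzeo [BM] found arbitrarily many on Kähler–Einstein manifolds and their products with tori. Ohno and Tomihisa [OT] treated nearly Kähler manifolds, and Ohno [O] found RS fields on a Berger sphere. Matsuno [M] found arbitrarily many on Sasakian three-spheres. He also proved that in dimension three a field of real rank two forces the metric to be locally trans-Sasakian and $\eta$-Einstein.

We show that in dimensions 4, 7 and 8 there is no obstruction, either from the topology or from the $C^0$ geometry.

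Let $\Sigma$ be the complex spinor bundle. Define real bundles $S,S'$, interchanged by Clifford multiplication, as follows.

- For $n=4$, they are $\Sigma^+$ and $\Sigma^-$, of real rank 4.
- For $n=7$, both are the real form of $\Sigma$, of rank 8.
- For $n=8$, they are the real forms of $\Sigma^+$ and $\Sigma^-$, of rank 8.

Let $S_{3/2}\subset TM\otimes S$ be the kernel of $\Psi\mapsto\sum\gamma_a\Psi_a$.

**Theorem A.** *Let $(M,g_0)$ be a closed Riemannian spin manifold of dimension 4, 7 or 8, and let $\Psi_0$ be any smooth section of $S_{3/2}$. Then there are a smooth metric $g$ and a smooth RS field $\Psi$ for $g$ such that $(g,\Psi)$ is arbitrarily $C^0$-close to $(g_0,\Psi_0)$. In particular, the metrics with a nowhere vanishing RS field are $C^0$-dense.*

The last assertion follows from the first because $\operatorname{rank}S_{3/2}>n$.

For the ordinary Dirac operator, the corresponding existence question is a well-known conjecture [BD, Conjecture A]: every closed spin manifold of dimension $n\ge3$ has a metric with a nonzero harmonic spinor. Hitchin [H] proved this for $n\equiv0,1,7 \pmod 8$, Bär [B1] for $n\equiv3\pmod4$, and Crowley, Schick and Steimle [CSS] for all $n\geq6$. Dimensions 4 and 5 remained open. See Lockman [L] for the status in 2026 and a conditional approach to dimension 4.

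**Theorem B.** *On every closed spin manifold of dimension 4 or 5, the smooth metrics with a nonzero harmonic spinor are $C^0$-dense. Hence the Bär–Dahl conjecture holds in every dimension $n\ge 3$.*

To prove Theorem A we treat the metric as an unknown and apply the following general result. Let $E,F$ be real vector bundles over $M$, let $\mathcal U\subset E$ be open, and let
$$P(u)=A(u)\nabla u+B(u)$$
be a smooth quasilinear first-order operator from sections of $\mathcal U$ to sections of $F$. For $\xi\in T_x^*M$, the symbol $A_\xi(u)v=A(u)(\xi\otimes v)$ is an $F_x$-valued one-form on the fibre $\mathcal U_x$. Its exterior derivative is
$$b_\xi(v,v')=(\partial_vA_\xi)v'-(\partial_{v'}A_\xi)v .$$
We call this vector a *bracket* at $u$ if $A_\xi(u)$ is surjective and $v,v'\in\ker A_\xi(u)$. We call $u\in\mathcal U_x$ *generating* if the brackets at $u$ span $F_x$.

**Theorem C.** *Let $u_0$ be a smooth section of $\mathcal U$ that is generating at every point of $\operatorname{supp}P(u_0)$. Then $u_0$ is a uniform limit of smooth solutions of $P(u)=0$. These can be chosen equal to $u_0$ outside any given neighbourhood of $\operatorname{supp}P(u_0)$.*

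No ellipticity is assumed. The proof uses corrugations in the tradition of Nash and Gromov [N, G], the fact from control theory that fast oscillations produce brackets [KJ], and an iteration at fixed frequencies in the spirit of Källén [K]. Theorem B uses the same oscillations together with Brouwer's fixed point theorem.

**Scope.** Theorem A fails in dimensions 3 and 5. There the vector field $i\langle\gamma_a\Psi,\Psi\rangle$ is a nonzero quadratic expression in $\Psi$. It is divergence-free for RS fields, and this property passes to uniform limits. We do not decide which manifolds admit RS fields in dimensions other than 4, 7 and 8.

## 2. Proof of Theorem C

Fix auxiliary metrics and connections, and write $\|\cdot\|_k$ for the $C^k$ norm. Rescale $P$ so that $\|P(u_0)\|_0\le1$. Let $\Omega$ be the given open neighbourhood of $\operatorname{supp}P(u_0)$, and let $r>0$ be the required accuracy.

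Near each point of $\operatorname{supp}P(u_0)$ choose brackets forming a basis of $F$. Extend their covectors to differentials of functions, and their arguments to sections of the kernel bundles. Apply a partition of unity to the dual bases. After shrinking $\Omega$ and $r$, we obtain functions $\varphi_1,\dots,\varphi_m$ on $M$, compact sets $K_j\subset M$, and smooth maps
$$v_j(u),\,v_j'(u)\in E_x,\qquad \ell_j(u)\in F_x^*,\qquad Q_j(u)\in\operatorname{Hom}(F_x,E_x),$$
defined on the tube $\{|u-u_0(x)|\le2r\}\subset\mathcal U$. With $A_j=A_{d\varphi_j}$, they satisfy
$$A_jv_j=A_jv'_j=0,\qquad v_j=v_j'=0\ \text{ off }K_j,\qquad A_jQ_j=1\ \text{ over }K_j,\tag{1}$$
$$\sum_j\ell_j(f)\,b_{d\varphi_j}(v_j,v'_j)=f\qquad(f\in F_x,\ x\in\Omega).\tag{2}$$
Put $c=2m+2$ and $N(s)=c(s+3)$.

**Lemma 1.** *For each integer $s\ge0$ there is $\epsilon_*(s)>0$ with the following property. Let $\epsilon\le\epsilon_*(s)$, and let $u$ be smooth with*
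$$\|u-u_0\|_0\le r,\qquad \|u\|_k\le\epsilon^{-k}\quad(1\le k\le N(s)),\qquad\|P(u)\|_0\le\epsilon^s .$$
*Suppose that the closed $3\epsilon$-neighbourhood of $\operatorname{supp}P(u)$ lies in $\Omega$. Then there is a smooth $w$, supported in that neighbourhood, with*
$$\|w\|_k\le\epsilon^{1+s/2-ck}\quad(0\le k\le N(s+1)),\qquad\|P(u+w)\|_0\le\epsilon^{c(s+1)}.$$

*Proof.* Write $N=N(s)$. Constants may depend on $s$ and the fixed data, but not on $u$ or $\epsilon$. We use additional variables $t\in\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$, with $\partial_j=\partial/\partial t_j$. In this proof, $f=O(\delta)$ means
$$\epsilon^{2k}|\nabla^k\partial_t^\alpha f|\le C_{k,\alpha}\,\delta\quad\text{for all }k,\alpha .$$

*Step 1: smoothing and scales.* Mollify $u$ and $P(u)$ in charts at scale $\epsilon^2$, using a compactly supported kernel whose moments of orders $1,\dots,N$ vanish. Call the results $\tilde u$ and $\tilde e$. The chain rule gives $\|P(u)\|_{N-1}\le C\epsilon^{-N}$, so
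$$\tilde u=O(1),\qquad\tilde e=O(\epsilon^s),\qquad\|u-\tilde u\|_1+\|P(u)-\tilde e\|_0\le C\epsilon^{N-2}.\tag{3}$$

Let $Z_\delta$ be the open $\delta$-neighbourhood of $\operatorname{supp}P(u)$. Then $\tilde e$ is supported in $Z_\epsilon$. Choose $h,\chi:M\to[0,1]$ with $k$-th derivatives bounded by $C_k\epsilon^{-k}$, such that

- $h=0$ on $Z_\epsilon$ and $h=1$ off $Z_{2\epsilon}$;
- $\chi=1$ on $Z_{2\epsilon}$ and $\chi=0$ off $Z_{3\epsilon}$.

Set
$$\kappa=\epsilon^{s/2+Nh},\qquad\lambda_j=\epsilon^{-2j-2}\quad(0\le j\le m),\qquad\rho_j=\kappa\lambda_j^{-1/2}\quad(1\le j\le m).$$
Then $\epsilon^2\nabla\log\kappa=O(1)$, $\rho_j=O(\epsilon^{2+s/2})$ and $\kappa^{-2}\tilde e=O(1)$.

*Step 2: the ansatz.* Call a section over $\Omega\times\mathbb T^m$ *admissible* if, for each $j$, it is independent of $t_j$ wherever $x\notin K_j$. An admissible section has *type* $0$ if it is independent of $t$. It has *type* $j\ge1$ if it depends only on $x,t_1,\dots,t_j$ and has mean zero in $t_j$.

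Successive averaging splits every admissible section uniquely into types $0,\dots,m$. A section $f$ of type $j\geq1$ vanishes off $K_j$ and has a unique primitive $\partial_j^{-1}f$ of type $j$.

Let $z=(z_0,\dots,z_m)=O(1)$ be $F$-valued, with $z_j$ of type $j$. Evaluating the fixed data at $\tilde u$, put
$$W_j=v_j\cos t_j+2\ell_j(z_0)\,v_j'\sin t_j+\epsilon\,Q_j\partial_j^{-1}z_j,\qquad U_j=\tilde u+\sum_{i=1}^j\rho_iW_i .$$
Then $W_j$ has type $j$, and $U_j-\tilde u=O(\epsilon^2)$. In particular, $U_j$ stays in the tube for small $\epsilon$. Define
$$\mathcal D=\nabla+\sum_j\lambda_j\,d\varphi_j\otimes\partial_j,\qquad \mathbf P(U)=A(U)\mathcal DU+B(U).$$
The substitution $t_j=\lambda_j\varphi_j(x)$ turns $\mathbf P$ into $P$.

*Step 3: expansion.* We have
$$\mathcal DU_{j-1}=O(\lambda_{j-1}),\qquad\mathcal D(\rho_jW_j)=\lambda_j\rho_j\big(d\varphi_j\otimes\partial_jW_j+O(\epsilon^2)\big).$$
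Also $\lambda_{j-1}=\epsilon^2\lambda_j$ and $\lambda_j\rho_j^2=\kappa^2$. Taylor expansion about $U_{j-1}$ therefore gives
$$\mathbf P(U_j)-\mathbf P(U_{j-1})=\lambda_j\rho_j\big[A_j\partial_jW_j+O(\epsilon^2)\big]+\kappa^2\big[(\partial_{W_j}A_j)\partial_jW_j+O(\epsilon^2)\big],$$
where $A_j$ and its derivative are evaluated at $\tilde u$.

The first summand denotes the part linear in $W_j$. Its coefficients depend only on $x,t_1,\dots,t_{j-1}$, so it has type $j$. By (1), $A_j\partial_jW_j=\epsilon z_j$.

By (2), the sum over $j$ of the second summands has mean $\kappa^2(z_0+O(\epsilon))$. Its component of type $i\ge1$ is $\kappa^2O(1)=\lambda_i\rho_iO(\epsilon^2)$. Hence
$$\mathbf P(U_m)-P(\tilde u)=\kappa^2\big(z_0+\epsilon R_0(z)\big)+\sum_{j\geq1}\epsilon\lambda_j\rho_j\big(z_j+\epsilon R_j(z)\big),\tag{4}$$
where $R_j(z)=O(1)$ has type $j$.

Write the Taylor remainders in integral form. This shows that $R$ is built from $z$ and fixed $O(1)$ quantities by finitely many smooth pointwise operations, averages, and applications of $\epsilon^2\nabla$, $\partial_j$ and $\partial_j^{-1}$. Consequently,
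$$z,z'=O(1),\quad z-z'=O(\delta)\quad\Longrightarrow\quad R(z)-R(z')=O(\delta).\tag{5}$$

*Step 4: finitely many corrections.* Put $z^{(0)}=(-\kappa^{-2}\tilde e,0,\dots,0)$ and $z^{(i+1)}=z^{(0)}-\epsilon R(z^{(i)})$. By (5), $z^{(i+1)}-z^{(i)}=O(\epsilon^{i+1})$. Thus $z=z^{(N)}$ satisfies
$$z+\epsilon R(z)=z^{(0)}+O(\epsilon^{N}).$$
For this $z$ define
$$w(x)=\chi(x)\sum_j\rho_j(x)\,W_j\big(x,\lambda_1\varphi_1(x),\dots,\lambda_m\varphi_m(x)\big).$$
Since $\lambda_m=\epsilon^{-c}$, we get $\|w\|_k\le C_k\epsilon^{2+s/2-ck}$. Moreover,
$$\|P(\tilde u+w)-P(\tilde u)+\tilde e\|_0\le C\epsilon^{N-c}.$$
On $Z_{2\epsilon}$ this follows from (4). Elsewhere it holds because $\tilde e=0$ and $\kappa\le\epsilon^N$.

Combining this with (3) gives $\|P(u+w)\|_0\le C\epsilon^{N-c-2}$. Since $N-c-2>c(s+1)$, both conclusions hold for small $\epsilon$. ∎

*Proof of Theorem C.* Set $\epsilon_{q+1}=\epsilon_q^c$. Choose $\epsilon_0$ so small that Lemma 1 applies to $u_0$ with $s_0=0$, that $\sum\epsilon_q<\min(r,\frac12)$, and that the closed $3\sum\epsilon_q$-neighbourhood of $\operatorname{supp}P(u_0)$ lies in $\Omega$.

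Given $(u_q,\epsilon_q,s_q)$, let $w_q$ be given by the lemma and put $u_{q+1}=u_q+w_q$. The hypotheses of the lemma then hold for $(u_{q+1},\epsilon_{q+1},s_q)$. Put $s_{q+1}=s_q+1$ if they also hold with $s_q+1$, and put $s_{q+1}=s_q$ otherwise.

We claim that $s_q\to\infty$. If $s_q=s$ for all $q\ge p$, then for $q>p$,
$$\|P(u_q)\|_0\le\epsilon_q^{s+1},\qquad\|u_q\|_k\le\|u_p\|_k+\tfrac12\epsilon_q^{-k}\quad(1\le k\le N(s+1)).$$
So the hypotheses with $s+1$ eventually hold, a contradiction.

For every $k$ we therefore have $\|w_q\|_k\le\epsilon_q$ for all large $q$. Thus $u_q$ converges in $C^\infty$ to the required solution. ∎

## 3. The brackets of the Rarita–Schwinger equation

Regard $V=(TM,g_0)$ as a fixed Euclidean bundle with spinor bundles $S,S'$. An isomorphism $\theta:TM\to V$ near the identity defines a metric $g=\theta^*g_0$ and identifies its spinors with those of $V$. Its Levi-Civita connection becomes the metric connection $\nabla^\theta$ on $V$ determined by $d\theta+\omega\wedge\theta=0$. We apply Theorem C to
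$$P(\theta,\Psi)=\sum_a\gamma_a\nabla^\theta_{\theta^{-1}e_a}\Psi\in\Gamma(V\otimes S'),\qquad\Psi\in\Gamma(S_{3/2}).$$

We now work in one fibre. For a skew matrix $W$ and a symmetric matrix $G$, put
$$\hat W=-\tfrac14\sum W_{ab}\gamma_a\gamma_b,\qquad(W\cdot\Psi)_a=\hat W\Psi_a+\sum_bW_{ab}\Psi_b,\qquad\tau(G)=\sum G_{ab}\gamma_a\Psi_b .$$
Let $\mathrm{Sym}_\xi$ be the space of symmetric $G$ with $G\xi=0$, and let $\mathcal K_\xi=\mathrm{Sym}_\xi\cap\ker\tau$. Call $\xi\neq0$ *regular* if $\tau:\mathrm{Sym}_\xi\to S'$ is onto.

**Lemma 2.** *Let $\xi$ be a regular unit covector and $G,G'\in\mathcal K_\xi$. Put*
$$W=[G,G'],\qquad Z=\frac{(\operatorname{tr}G')G-(\operatorname{tr}G)G'}{n-2}.$$
*Then the following vector is a bracket:*
$$b=-\gamma_\xi(W\cdot\Psi)+4\,\xi\otimes\gamma_\xi\hat W\Psi(\xi)-\sum_ae_a\otimes\gamma(Ze_a)\Psi(\xi).\tag{6}$$

*Proof.* Take $e_0=\xi$, and let $j,k\geq1$. Restrict the one-form $A_\xi$ to the coframes $h\theta$ with $h\in GL(\xi^\perp)$. For all of these, $\xi$ is represented by $e_0$. Write $H=dh\,h^{-1}=K+X$, with $K$ symmetric and $X$ skew.

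By the structure equation, a first derivative $\xi\otimes H\theta$ of the coframe contributes
$$\omega(e_0)=-X,\qquad\omega(e_j)=(Ke_j)e_0^T-e_0(Ke_j)^T$$
to the connection form. Therefore
$$A_\xi=\gamma_0\big(d\Psi-X\cdot\Psi+\tfrac12(\operatorname{tr}K)\Psi-L_K\Psi\big),\tag{7}$$
where
$$(L_K\Psi)_0=-\sum K_{jk}\gamma_0\gamma_j\Psi_k,\qquad(L_K\Psi)_j=\sum_kK_{jk}\gamma_0\gamma_k\Psi_0 .$$

Let $G=K-(\operatorname{tr}K)\mathrm{Id}_{\xi^\perp}$. The map $K\mapsto G$ is an automorphism of $\mathrm{Sym}_\xi$, and $\sum\gamma_a(L_K\Psi)_a=\tau(G)$. Since $d\Psi$ ranges over $S_{3/2}$, regularity implies that $A_\xi$ is onto. If $\tau(G)=0$, then $\big(K,\ L_K\Psi-\frac12(\operatorname{tr}K)\Psi\big)$ lies in $\ker A_\xi$.

Differentiate (7), using $dH=H\wedge H$, and evaluate on two such vectors. The result is
$$b=\gamma_0\big(-[K,K']\cdot\Psi+[L_K,L_{K'}]\Psi\big).$$
Here $[K,K']=W$ and $(\operatorname{tr}K)K'-(\operatorname{tr}K')K=Z$. The condition $\tau(G)=0$ gives $(L_K\Psi)_0=-(\operatorname{tr}K)\Psi_0$. Hence
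$$([L_K,L_{K'}]\Psi)_0=4\hat W\Psi_0,\qquad([L_K,L_{K'}]\Psi)_j=\gamma_0\gamma(Ze_j)\Psi_0 ,$$
which proves (6). ∎

In the next two sections, $\eta\in V\otimes S'$ denotes a vector orthogonal to all the brackets (6). To prove that $(\theta,\Psi)$ is generating, it suffices to show that $\eta=0$. This is a condition on $\Psi$ alone.

## 4. Theorem A in dimensions seven and eight

For a skew matrix $Y$, let $r(Y)$ be the rank of $G\mapsto[Y,G]$ on symmetric matrices. It is also the rank of the two-form $\operatorname{tr}(Y[G,G'])$, on symmetric or on trace-free symmetric matrices. We use two facts.

**(a)** If this two-form vanishes on a subspace of codimension $d$, then $r(Y)\le2d$.

**(b)** If $k\ge5$ and $0\ne Y\in\mathfrak{so}(k,\mathbb C)$, then $r(Y)\ge8$.

Fact (a) is linear algebra. For (b), the sets $\{r\le\text{const}\}$ are closed invariant cones, so each nonzero one contains a highest root vector. That vector has Jordan type $(2,2,1,\dots,1)$. On symmetric matrices it has three blocks of size 3 and $2(k-4)$ blocks of size 2, so its rank is $2k-2$.

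**Proposition 3.** *Let $n=7$ or $8$. Suppose that $\Psi\in S_{3/2}$ has a regular covector and that $|\Psi(x)|$ is not a constant multiple of $|x|$. Then $\Psi$ is generating.*

*Proof. Step 1: passing to the null cone.* Complexify, extending all inner products bilinearly. The regular covectors form a nonempty Zariski open set, over which the $\mathcal K_\xi$ form a vector bundle.

For non-unit $\xi$, the middle term of (6) acquires the factor $\langle\xi,\xi\rangle^{-1}$. The identity $\langle\xi,\xi\rangle\langle\eta,b\rangle=0$ is polynomial in $(\xi,G,G')$. By analytic continuation it holds for all complex regular $\xi$ and all $G,G'\in\mathcal K_\xi$.

Let $\xi$ be null with $\langle\Psi(\xi),\Psi(\xi)\rangle\ne0$. By hypothesis, such $\xi$ are dense in the null cone. Approach $\xi$ by regular covectors and take a convergent subsequence of their kernels. We obtain a subspace $\mathcal K'\subset\mathcal K_\xi$, of codimension 8 in $\mathrm{Sym}_\xi$, with
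$$\big\langle\eta(\xi),\gamma_\xi\widehat{[G,G']}\,\Psi(\xi)\big\rangle=0\qquad(G,G'\in\mathcal K').\tag{8}$$

*Step 2: $\gamma_\xi\eta(\xi)=0$.* Choose a null $\xi'$ with $\langle\xi,\xi'\rangle=1$. Put $U=\{\xi,\xi'\}^\perp$ and $\psi=\gamma_\xi\Psi(\xi)$. Every $G\in\mathrm{Sym}_\xi$ is uniquely $\bar G+G_v$, where $\bar G$ is trace-free symmetric on $U$ and
$$G_v=\xi v^T+v\xi^T-\langle\xi,v\rangle\mathrm{Id},\qquad v\in V_{\mathbb C}.$$

We claim that $R(v):=\tau(G_v)=\gamma_\xi\Psi(v)+\gamma_v\Psi(\xi)$ has rank at least 5. First,
$$\langle\psi,R(v)\rangle=\langle\xi,v\rangle\langle\Psi(\xi),\Psi(\xi)\rangle .$$
Thus $\psi\ne0$ and $R(\xi')\notin R(\xi^\perp)$. For $v\in U$ we have $\gamma_\xi R(v)=-\gamma_v\psi$. This map has isotropic kernel in $U$, so its rank is at least 3. Finally, $R(\xi)=2\psi$ is a nonzero element of $\ker\gamma_\xi$. This proves the claim.

It follows that $\{\bar G:G\in\mathcal K'\}$ has codimension at most $8-\operatorname{rank}R\le3$ among the trace-free symmetric matrices on $U$. The commutator $[G,G']$ differs from $[\bar G,\bar G']$ by an element of $\xi\wedge U$, and such an element does not contribute to (8).

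Define $Y\in\mathfrak{so}(U)$ by $\operatorname{tr}(YW)=\langle\eta(\xi),\hat W\psi\rangle$. By (8) and (a), $r(Y)\le6$. By (b), $Y=0$.

The four-dimensional space $\gamma_\xi S_{\mathbb C}$ is a standard module for $\mathfrak{so}(U)\cong\mathfrak{sp}_4$ or $\mathfrak{sl}_4$. It therefore equals $\mathfrak{so}(U)\psi$. Hence $\eta(\xi)\perp\gamma_\xi S_{\mathbb C}$, that is, $\gamma_\xi\eta(\xi)=0$.

*Step 3: the remaining possibility.* The quadratic map $x\mapsto\gamma_x\eta(x)$ vanishes on the null cone, so it equals $-|x|^2\phi$ for some $\phi\in S$. Thus $\eta(x)=\gamma_x\phi$. Suppose that $\phi\neq0$, and normalize $|\phi|=1$.

Return to real regular unit covectors $\xi$. Since $\operatorname{tr}Z=0$, formula (6) gives
$$0=\langle\eta,b\rangle=2\langle\phi,\hat W\Psi(\xi)\rangle .$$
Now define $Y\in\mathfrak{so}(\xi^\perp)$ by $\operatorname{tr}(YW)=\langle\phi,\hat W\Psi(\xi)\rangle$ for all $W\in\mathfrak{so}(\xi^\perp)$. If $\Psi(\xi)\ne0$, then $\mathrm{Id}_{\xi^\perp}\notin\mathcal K_\xi$. The two-form of $Y$ then vanishes on $\mathcal K_\xi\oplus\mathbb R\,\mathrm{Id}_{\xi^\perp}$, which has codimension 7. So $r(Y)\le14$.

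Recall that a unit spinor $\phi$ of $\mathbb R^7$ defines the $G_2$ cross product, through the three-form $\langle\phi,\gamma_x\gamma_y\gamma_v\phi\rangle$. Every spinor is uniquely $\alpha\phi+\gamma_v\phi$.

If $n=8$, apply this to $\xi^\perp\cong\mathbb R^7$. A nonzero element of $S_{3/2}$ cannot have rank one, so $\Psi(\xi)\notin\mathbb R\phi$ for generic $\xi$. Then $Y$ is a nonzero multiple of $x\mapsto v\times x$, with $v\neq0$. Its symmetric commutant has dimension $9+1$. So $r(Y)=28-10=18$, a contradiction.

If $n=7$, write $\Psi(x)=\alpha(x)\phi+\gamma(Cx)\phi$. Since $\Psi\in S_{3/2}$, we have $\operatorname{tr}C=0$. Also $\langle\phi,\tau(G)\rangle=-\operatorname{tr}(GC)$, so regularity shows that $C$ is not skew. For generic unit $\xi$, the vector $v=C\xi$ therefore satisfies $0<|\langle v,\xi\rangle|<|v|$.

In this case $Y$ is a nonzero multiple of the compression of $x\mapsto v\times x$ to $\xi^\perp$. That compression has eigenvalues $\pm i|v|$, each twice, and $\pm i\langle v,\xi\rangle$. Its symmetric commutant has dimension $4+1$. So $r(Y)=21-5=16$, again a contradiction. ∎

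*Proof of Theorem A for $n=7,8$.* Fix a real $\xi\neq0$. The restriction $\Psi|_{\xi^\perp}$ of an element of $S_{3/2}$ is arbitrary. So for each $\phi\ne0$, the condition $\phi\perp\tau(\mathrm{Sym}_\xi)$ imposes $n(n-1)/2$ independent linear equations on $\Psi$. Letting $\phi$ vary, the $\Psi$ with no regular covector have codimension at least $n(n-1)/2-7\geq14$.

The multiples of isometric maps $V\to S$ form a set of dimension 29, whereas $\dim S_{3/2}\ge48$.

The set excluded in Proposition 3 is thus invariant, semialgebraic and of codimension greater than $n$. A small generic perturbation of $\Psi_0$ avoids it, and Theorem C applies. ∎

## 5. Theorem A in dimension four

### Normal form

Every $\Psi\in S_{3/2}$ can be written
$$\Psi(x)=\gamma(Cx)\chi,\tag{9}$$
with $\chi\in S'$ a unit spinor and $C$ symmetric and trace-free.

To see this, define $C^\chi$, linearly in $\chi$, by $\langle C^\chi x,x'\rangle=\langle\Psi(x),\gamma_{x'}\chi\rangle$. Then (9) holds with $C=C^\chi$ for every unit $\chi$. The equation $\sum\gamma_a\Psi_a=0$ says that $\operatorname{tr}C^\chi=0$ and that the skew part of $C^\chi$ lies in the three-dimensional ideal of $\mathfrak{so}(4)$ acting trivially on $S'$. Since $\dim S'=4$, the skew part vanishes for some unit $\chi$.

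We single out two invariant subsets of the 12-dimensional space $S_{3/2}$.

Let $\mathcal E_1$ be the closed semialgebraic set of those $\Psi$ with a form (9) in which $C$ has at most two distinct eigenvalues. Pairs $(C,\chi)$ with a triple eigenvalue depend on $4+3$ parameters. If $C=a\operatorname{diag}(1,1,-1,-1)$, then $\Psi(x)=\gamma_0\gamma_1\gamma_x(a\gamma_0\gamma_1\chi)$. This depends on at most $2+4$ parameters, because $\gamma_0\gamma_1|_S$ lies in a two-sphere. Hence $\operatorname{codim}\mathcal E_1\ge5$.

Let $\mathcal E_2$ be the set of $\Psi$ of real rank two. Its elements are
$$e_0\otimes\gamma_0\zeta-e_1\otimes\gamma_1\zeta,\qquad e_0,e_1\text{ orthonormal},\quad0\ne\zeta\in S'.\tag{10}$$
It fibres over the Grassmannian of two-planes with fibre $\mathbb R^4\setminus0$, and it is a submanifold of codimension 4.

**Proposition 4.** *Every $\Psi\notin\mathcal E_1\cup\mathcal E_2$ is generating.*

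*Proof.* Diagonalize $Ce_a=c_ae_a$, for $0\le a\le3$. There are at least three distinct eigenvalues, and at most one $c_a$ vanishes.

The spaces $S,S'$ are quaternionic lines, and (6) is equivariant under $\mathrm{Spin}(4)\times Sp(1)$. Each $\operatorname{diag}(\varepsilon_0,\dots,\varepsilon_3)\in SO(4)$ has a lift to this group that fixes $\chi$, and hence $\Psi$. This lift acts by $\varepsilon_a$ on
$$F_a=\operatorname{span}\{e_k\otimes\gamma_k\gamma_a\chi:0\le k\le3\}.$$
These four characters are distinct, and $V\otimes S'=\bigoplus F_a$. After relabelling, we may therefore assume that
$$\eta=\sum_kh_k\,e_k\otimes\gamma_k\gamma_0\chi,\qquad h_k\in\mathbb R .$$

**Claim.** *If $c_0\ne c_1$, then*
$$h_0=h_1,\qquad(c_0+c_1)\big(h_0(c_0+3c_1)+h_2c_3+h_3c_2\big)=0.\tag{11}$$
*The same holds after any permutation of the indices $1,2,3$.*

To prove the claim, replace $e_3$ by $-e_3$ if necessary, so that $\gamma_0\gamma_1=\gamma_2\gamma_3$ on $S'$. Put
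$$\xi=\cos t\,e_0+\sin t\,e_1,\qquad f=-\sin t\,e_0+\cos t\,e_1,$$
$$\mu=\tfrac12(c_2+c_3)=-\tfrac12(c_0+c_1),\qquad\delta=\tfrac12(c_2-c_3),$$
$$\sigma=(c_0-c_1)\sin^2t,\qquad y=(c_1-c_0)\sin t\cos t,\qquad q=c_1+\sigma .$$
Then
$$C\xi=(c_0-\sigma)\xi+yf,\qquad Cf=y\xi+qf,\qquad y\sin t=-\sigma\cos t,\qquad y^2=\sigma(c_0-c_1-\sigma).$$

We first check regularity. Write $xx'$ for the matrix $x(x')^T$. Use the orthonormal basis $\chi$, $\chi_1=\gamma_\xi\gamma_f\chi$, $\chi_2=\gamma_\xi\gamma_2\chi$, $\chi_3=\gamma_\xi\gamma_3\chi$ of $S'$. Then
$$\tau(ff)=-q\chi-y\chi_1,\qquad\tau(e_je_j)=-c_j\chi\ \ (j=2,3),\qquad\tau(e_2e_3+e_3e_2)=-2\delta\chi_1,$$
$$\tau(fe_2+e_2f)=-y\chi_2+(c_2-q)\chi_3,\qquad\tau(fe_3+e_3f)=(q-c_3)\chi_2-y\chi_3 .$$
The vectors in the first line span $\operatorname{span}\{\chi,\chi_1\}$ when $y\ne0$. The two in the second line have determinant
$$(c_1-c_2)(c_1-c_3)-4\mu\sigma .$$
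This vanishes identically in $t$ only if $C$ has two double eigenvalues. So $\xi$ is regular for generic $t$.

The same formulas show that $\mathcal K_\xi$ contains
$$G=-c_3e_2e_2+c_2e_3e_3,\qquad G'=2\delta\,ff-q(e_2e_2-e_3e_3)-y(e_2e_3+e_3e_2).$$
For this pair,
$$W=2\mu y(e_2e_3-e_3e_2),\qquad\hat W=-\mu y\gamma_2\gamma_3,\qquad Z=\delta(G-G').$$

We compute $\langle\eta,b\rangle=\sum_kh_k\langle\chi,\gamma_0\gamma_kb_k\rangle$. We use $\gamma_0\gamma_1\gamma_2\gamma_3\chi=-\chi$, and $\langle\chi,\gamma_j\gamma_k\chi\rangle=0$ for $j\ne k$. After division by $\cos t$, the three terms of (6) contribute, respectively,
$$\mu\sigma\big(h_0c_0-h_1c_1+h_2(2c_3-c_2)+h_3(2c_2-c_3)\big),$$
$$4\mu\sigma\big(h_1(c_0-\sigma)-h_0(c_0-c_1-\sigma)\big),$$
$$\beta+2\delta^2\sigma(h_0-h_1)+2\mu\delta\sigma(h_2-h_3).$$
Here $\beta=\delta c_0\big(h_1(c_2-c_3)+h_2(c_3-c_1)+h_3(c_1-c_2)\big)$ is independent of $t$.

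The sum is a polynomial in $\sigma$ that vanishes identically. Its quadratic coefficient is $4\mu(h_0-h_1)$, and its linear coefficient is
$$(h_0-h_1)\big(2\delta^2+\mu(4c_1-3c_0)\big)+\mu\big(h_1(c_0+3c_1)+h_2c_3+h_3c_2\big).$$
Since $(\mu,\delta)\ne(0,0)$, the claim follows.

Suppose now that $c_0$ is a simple eigenvalue. By (11), all the $h_k$ are equal, and $h_0c_j(c_0+c_j)=0$ for $j=1,2,3$. If $h_0\ne0$, then each $c_j$ is $0$ or $-c_0$. As $\operatorname{tr}C=0$, at least two eigenvalues vanish, which is excluded. So $\eta=0$.

Otherwise we may assume $c_0=c_3$. Then $c_0,c_1,c_2$ are distinct, and
$$c_1+c_2=-2c_0\ne0,\qquad c_0+c_1=-(c_0+c_2)=\tfrac12(c_1-c_2)\ne0 .$$
Applying the claim to the indices 1 and 2 gives $h_0=h_1=h_2$ and
$$(2c_1-c_2)h_0+c_2h_3=0,\qquad(2c_2-c_1)h_0+c_1h_3=0 .$$
The determinant is $2(c_1^2-c_2^2)\ne0$, so again $\eta=0$. ∎

### The points of rank two

Perturb $\Psi_0$ to a section $\Psi$ that avoids $\mathcal E_1$ and meets $\mathcal E_2$ transversally, at finitely many points. We will solve the equation exactly near these points without creating new ones.

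Let $\mathcal T$ be the tangent space of $\mathcal E_2$ at an element (10). We claim that
$$\sum_a\gamma_a\mathcal T=V\otimes S'.\tag{12}$$
Indeed, $\mathcal T$ contains $e_0\otimes\gamma_0\zeta'-e_1\otimes\gamma_1\zeta'$ for every $\zeta'$. Applying $\gamma_0$ and $\gamma_2$ gives all the vectors $e_0\otimes\zeta''\pm e_1\otimes\gamma_0\gamma_1\zeta''$, and hence all of $\operatorname{span}\{e_0,e_1\}\otimes S'$. Rotating $e_0$ towards $e_k$, for $k=2,3$, shows that $e_k\otimes\gamma_0\zeta+e_0\otimes\gamma_k\zeta\in\mathcal T$. The Clifford multiples of these vectors supply the remaining directions.

At a point where $\Psi\in\mathcal E_2$, choose centred coordinates $x$ and a local orthonormal frame of $V$ such that $\theta=dx$ at the origin. After a $C^0$-small change of $\theta$, we have $\theta=dx$ near the origin. There $P=\sum\gamma_a\partial_a\Psi$. By (12), there are $\Phi_a\in\mathcal T$ such that
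$$\Psi'(x)=\Psi(0)+\sum_ax^a\big(\partial_a\Psi(0)+\Phi_a\big)$$
solves $\sum\gamma_a\partial_a\Psi'=0$.

Let $\pi$ be a local submersion to $\mathbb R^4$ with zero set $\mathcal E_2$. On every convex combination of $\Psi(x)$ and $\Psi'(x)$, its value is
$$d\pi\Big(\sum_ax^a\partial_a\Psi(0)\Big)+O(|x|^2).$$
By transversality, this is nonzero for small $x\ne0$. So we can use a cutoff in a small ball to replace $\Psi$ by $\Psi'$ near the origin. This change is $C^0$-small and creates no new intersections with $\mathcal E_1\cup\mathcal E_2$.

After doing this at each of the finitely many points, Proposition 4 shows that $(\theta,\Psi)$ is generating on $\operatorname{supp}P(\theta,\Psi)$. Theorem C completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Let $n=4$ or $5$, and fix a metric $g_0$. Let $\Sigma$ be the complex spinor bundle of $V=(TM,g_0)$. Write $D_\theta$ for the Dirac operator of $\theta^*g_0$ acting on $\Sigma$, and put $D=D_{\mathrm{id}}$.

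We use only coframes with $\det\theta=1$, so that all the $D_\theta$ are symmetric on the same space $L^2(\Sigma)$. Real three-forms act on $\Sigma$ by Hermitian endomorphisms.

### Oscillating metrics produce arbitrary three-forms

A special case of the following effect, on the three-torus, appears in [DLV].

**Lemma 5.** *Let $T$ be a smooth real three-form. There are smooth $\theta$ with $\det\theta=1$, arbitrarily $C^0$-close to the identity, such that the coefficients of $D_\theta$ are arbitrarily $C^0$-close to those of $D+T$. If $T$ depends smoothly on a parameter in a compact ball, then so does $\theta$, and the approximation is uniform.*

*Proof.* Start with any smooth coframe $\theta$ of determinant one, and a form $f\,dx^1\wedge dx^2\wedge dx^3$ compactly supported in a chart. Transfer $dx^1,dx^2,dx^3$ to $V$ using $\theta$, and apply Gram–Schmidt to obtain $e_0,e_1,e_2$. Then $dx^1=\nu e_0$ with $\nu>0$, and the form acts as $\tilde f\gamma_0\gamma_1\gamma_2$ for some function $\tilde f$.

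For compactly supported functions $a,a'$, put
$$K=a(e_1e_1^T-e_2e_2^T),\qquad K'=a'(e_1e_2^T+e_2e_1^T),$$
$$\theta_\lambda=\exp\!\big(\lambda^{-1/2}(K\cos\lambda x^1+K'\sin\lambda x^1)\big)\,\theta .$$
Then $\det\theta_\lambda=1$ and $\theta_\lambda\to\theta$ uniformly. In the uniform norm,
$$\nabla\theta_\lambda=\nabla\theta+dx^1\otimes H_\lambda\theta_\lambda+O(\lambda^{-1/2}),$$
where $H_\lambda$ is a trace-free endomorphism of $\operatorname{span}\{e_1,e_2\}$. The expansion $(e^Y)'e^{-Y}=Y'+\frac12[Y,Y']+\cdots$ shows that its skew part is
$$X_\lambda=\tfrac12[K,K']+O(\lambda^{-1/2}).$$

The computation giving (7) applies to ordinary spinors, with the term $L_K$ omitted. So the trace-free symmetric part of $H_\lambda$, although large, contributes exactly zero to $D_{\theta_\lambda}$. The skew part contributes $-\nu\gamma_0\hat X_\lambda$. Hence
$$D_{\theta_\lambda}\longrightarrow D_\theta+\tfrac12\nu aa'\,\gamma_0\gamma_1\gamma_2,$$
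with uniform convergence of the coefficients. Take $a=1$ on $\operatorname{supp}f$, and $a'=2\tilde f/\nu$.

A general $T$ is a finite sum of such forms. Add them one at a time, choosing each frequency sufficiently large. Every choice can be made smoothly and uniformly in the parameter. ∎

### A zero mode of $D+T_0$

For a nonzero spinor $\psi$ at a point, we have
$$\Lambda^3\cdot\psi=\Sigma^-\quad(n=4,\ \psi\in\Sigma^+),\qquad\Lambda^3\cdot\psi=(i\psi)^\perp\quad(n=5),\tag{13}$$
where the orthogonal complement is the real one. For $n=4$, three-forms act on $\Sigma^+$ as vectors do. For $n=5$, the volume element acts as $\pm i$, so three-forms act as $i\,\mathfrak{spin}(5)=i\,\mathfrak{sp}(2)$, and $Sp(2)$ is transitive on $S^7$.

We choose a smooth spinor field $\psi$, with zero set $Z$, as follows.

- If $n=5$, let $\psi$ be an eigenspinor of $D$. By Bär's theorem [B2], the zero set of a nonzero eigenspinor has Hausdorff dimension at most $n-2$. So $Z$ has measure zero and $M\setminus Z$ is connected.

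- If $n=4$, take a section of $\Sigma^+$ with nondegenerate zeros. Modify it near each zero, without creating new zeros, so that its derivative there is $x\mapsto\gamma(Cx)\chi$ for a unit $\chi\in\Sigma^-$. Here $C$ is $\operatorname{diag}(1,1,-1,-1)$ or $\operatorname{diag}(1,1,1,-3)$, chosen to match the local degree. Since $\operatorname{tr}C=0$, the spinor $D\psi$ vanishes at each zero.

In both cases, off $Z$ we have $D\psi\in\Lambda^3\cdot\psi$, and $|D\psi|/|\psi|$ is bounded. Let $T_0$ be the pointwise solution of $T_0\psi=-D\psi$ of least norm. It is a bounded three-form, smooth off $Z$.

The operator $L_0=D+T_0$ is self-adjoint with domain $W^{1,2}$ and has compact resolvent. Its kernel $\mathcal N$ contains $\psi$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\mathcal N$.

### The zero mode survives approximation

Consider symmetric operators $L:W^{1,2}\to L^2$ close to $L_0$ in operator norm. If $n=4$, we require that they interchange $\Sigma^+$ and $\Sigma^-$.

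The operator $(1-\Pi)L$ is invertible from $W^{1,2}\cap\mathcal N^\perp$ to $\mathcal N^\perp$. So there is a unique $\psi_L\in\psi+\mathcal N^\perp$ with
$$\Phi(L):=L\psi_L\in\mathcal N .$$
The map $\Phi$ is smooth, and
$$\Phi(L_0+T)=\Pi T\psi+O(\|T\|_0^2).\tag{14}$$

Define the finite-dimensional real vector space
$$\mathcal Y=\mathcal N\cap L^2(\Sigma^-)\quad(n=4),\qquad\mathcal Y=\{\phi\in\mathcal N:\operatorname{Im}\langle\phi,\psi\rangle_{L^2}=0\}\quad(n=5).$$
Then $\Phi$ takes values in $\mathcal Y$. For $n=4$ this follows from chirality. For $n=5$ it holds because $\langle\Phi(L),\psi\rangle=\langle L\psi_L,\psi_L\rangle$ is real.

We claim that $T\mapsto\Pi T\psi$ maps the smooth three-forms onto $\mathcal Y$. Suppose that $\phi\in\mathcal Y$ is real-orthogonal to the image. Off $Z$, the spinor $\phi$ is smooth and pointwise orthogonal to $\Lambda^3\cdot\psi$. If $n=4$, then (13) gives $\phi=0$. If $n=5$, it gives $\phi=if\psi$ off $Z$, with $f$ real and smooth. Then
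$$0=L_0\phi=i\gamma(df)\psi ,$$
so $f$ is constant on the connected set $M\setminus Z$. The condition $\phi\in\mathcal Y$ forces $f=0$. This proves the claim.

Choose smooth three-forms $T_y$, linear in $y\in\mathcal Y$, with $\Pi T_y\psi=y$. By (14), there is $r>0$ such that
$$|\Phi(L_0+T_y)-y|\le r/2\qquad(|y|\le r).$$

Approximate $T_0$ in $L^n$ by a smooth three-form $T_0'$. By the Sobolev and Hölder inequalities, $D+T_0'$ is then close to $L_0$ as an operator $W^{1,2}\to L^2$. Apply Lemma 5 to the family $T_0'+T_y$. We obtain a continuous family of smooth coframes $\theta_y$, arbitrarily $C^0$-close to the identity, with
$$|\Phi(D_{\theta_y})-y|\le r\qquad(|y|\le r).$$

By Brouwer's theorem, the map $y\mapsto y-\Phi(D_{\theta_y})$ has a fixed point in this ball. For that $y$, the operator $L=D_{\theta_y}$ satisfies $L\psi_L=0$. Since $\Pi\psi_L=\psi\ne0$, the spinor $\psi_L$ is a nonzero harmonic spinor for the smooth metric $\theta_y^*g_0$. ∎
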